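\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\usepackage{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}\newcommand{\m}{\mathfrak m}\newcommand{\dd}{\mathfrak d}
\newcommand{\eps}{\boldsymbol\varepsilon}\newcommand{\RG}{R\Gamma}\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Ind}{\operatorname{Ind}}\newcommand{\len}{\operatorname{len}}\newcommand{\tam}{\operatorname{tam}}
\newcommand{\ex}{\operatorname{ex}}\newcommand{\df}{\operatorname{df}}\newcommand{\Col}{\operatorname{Col}}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\Fil}{\operatorname{Fil}}\newcommand{\Gal}{\operatorname{Gal}}
\newtheorem{theorem}{Theorem}[section]
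\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{The relative $p$-parity conjecture without self-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. Garai, Jha and Shekhar proved the relative $p$-parity conjecture for congruent symplectic self-dual Panchishkin representations, under Iwasawa-theoretic hypotheses. We extend their theorem to representations that need not be self-dual, but are skew-Hermitian for a ramified involution of the coefficient field. Here the root number, normalized by a period and reduced modulo the maximal ideal, governs the parity of the Selmer rank plus the length of the Tate--Shafarevich group and of the Tamagawa factors. We prove that the truth of this parity formula depends only on the multiplicities modulo $2$ of the symplectic residual constituents of dimension at least four. No Panchishkin condition or Iwasawa-theoretic hypothesis is needed. As an application, for every newform of even weight with non-zero central value, the exponent predicted by the Bloch--Kato formula is correct modulo $2$ at every odd prime of the Hecke field that is ramified over the real subfield.
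\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{$p$-parity conjectures with and without self-duality}
Throughout, $p$ is an odd prime and $E\subset\bar\Q_p$ is a finite extension of $\Q_p$, with ring of integers $\OO$, uniformizer $\pi$, normalized valuation $v$ and residue field $k$. Let $\m$ be the maximal ideal of $\OO_{\C_p}$. Let $V$ be an $E$-linear representation of $G_\Q$ that is geometric, that is, unramified almost everywhere and de Rham at $p$. Put $V'=V^*(1)$ and $r(V)=\dim_EH^1_f(\Q,V)$, and write $\bar V$ for the semisimplified reduction of $V$ over $\bar\F_p$. If $V$ is pure and symplectic self-dual, the $p$-parity conjecture predicts that its root number is $W(V)=(-1)^{r(V)}$.

Many motives of weight $-1$ are not self-dual, for example those of newforms with nebentypus and of abelian varieties twisted by complex Artin representations. A polarization then gives only a skew-Hermitian pairing, and the root number is no longer a sign. It nevertheless carries a parity at the primes that ramify over the real subfield of the coefficient field.

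\begin{definition}
Let $\iota$ be an automorphism of $E$ with $\iota^2=1$ that acts trivially on $k$. Choose $\pi$ with $\pi^\iota=\pm\pi$; the sign is $-$ exactly when $\iota\ne1$. A geometric representation $V$ is \emph{polarized} if
\begin{enumerate}
\item it has a perfect equivariant pairing $V\times V\to E(1)$, linear in the first variable, with $\langle y,x\rangle=-\langle x,y\rangle^\iota$;
\item no finite Euler factor of $L(V,s)$ has a pole at $s=0$.
\end{enumerate}
\end{definition}

Condition (2) holds if $V$ is pure of weight $-1$. For $\iota=1$, condition (1) is symplectic self-duality. Representations over other number fields are included by induction to $\Q$.

Let $T\subset V$ be a stable lattice and $\omega$ a basis of $t_V=D_\dR(V)/\Fil^0$. In \S\ref{ss:b} we define an integer $b(T,\omega)$, the valuation of the algebraic side of the Bloch--Kato formula, and an algebraic number $\Omega(T,\omega)$, a period of $\det V$. If the pairing is perfect on $T$, then
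\[
b(T,\omega)\equiv\len_\OO\Sha(T)+\sum_\ell\tam_\ell(T)\pmod2,
\]
where $\Sha(T)$ is the Selmer group of $V/T$ modulo its divisible part and $\tam_\ell$ is the valuation of the Tamagawa factor. Put
\[
\dd(V)=(-1)^{r(V)}\,(\pi^\iota/\pi)^{b(T,\omega)}\,W(V)\,\Omega(T,\omega).
\]

\begin{conjecture}\label{conj}
Every polarized representation satisfies $\dd(V)\equiv1\pmod\m$.
\end{conjecture}

For $\iota=1$ we have $\Omega=1$, and this is the $p$-parity conjecture. For $\iota\neq1$ it reads
\[
W(V)\,\Omega(T,\omega)\equiv(-1)^{r(V)+b(T,\omega)}\pmod\m .
\]
This is a mod $2$ form of the leading term formula of \cite{BK,FP}; see Theorem \ref{B}. The relative conjecture for a pair $V_1,V_2$ is the congruence $\dd(V_1)\equiv\dd(V_2)\pmod\m$.

\subsection{Previous works}
For symplectic representations, the relative conjecture was proved in families by Nekov\'a\v r \cite{Ne2} and Pottharst--Xiao \cite{PX}. Mazur and Rubin \cite{MR} reduced the case of congruent representations to a local problem. Nekov\'a\v r solved that problem at $\ell\ne p$ \cite{Ne4} and in some potentially Barsotti--Tate cases \cite{Ne5}. Burungale--Kobayashi--Nakamura--Ota \cite{BKNO} solved it in rank two over $\Q_p$.

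Garai, Jha and Shekhar \cite[Theorem 1.4]{GJS} treat pure, residually isomorphic symplectic representations of any rank. They assume the Panchishkin condition, that the two filtrations agree modulo $\pi$, and that the cyclotomic Selmer group is cotorsion with $\mu=0$.

Traces of the Hermitian phenomenon appear in several places. Stein \cite{St} used twists of elliptic curves of odd rank by characters of order $p$ to find Tate--Shafarevich groups of non-square order; see also \cite{Ko}. Skew-Hermitian Cassels--Tate pairings are used in \cite{MR}. Dokchitser--Evans--Wiersema \cite{DEW} study the constraints that complex root numbers impose on twisted $L$-values.

\subsection{Aim of the article}
We remove self-duality from the theorem of \cite{GJS}, so that it becomes a statement about Tate--Shafarevich groups as well as ranks. We also remove its hypotheses at $p$ and over the cyclotomic tower, and show that only a small part of the residual representation matters.

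\subsection{Main results on the relative $p$-parity conjecture}
An irreducible $\bar\F_p$-representation $M\cong M'$ is \emph{symplectic} or \emph{orthogonal} according as its pairing to $\bar\F_p(1)$ is alternating or symmetric.

\begin{theorem}\label{main}
For a polarized representation $V$, the number $\dd(V)$ is congruent modulo $\m$ to a sign that is independent of $T$, $\omega$ and the pairing.

Let $V_1$ and $V_2$ be polarized, possibly with different dimensions, coefficient fields and involutions. Suppose that every irreducible symplectic representation of dimension at least $4$ occurs in $\bar V_1$ and $\bar V_2$ with multiplicities of the same parity. Then
\[
\dd(V_1)\equiv\dd(V_2)\pmod\m .
\]
\end{theorem}

For trivial involutions the conclusion is $W(V_1)/W(V_2)=(-1)^{r(V_1)-r(V_2)}$, so this contains \cite[Theorem 1.4]{GJS}.

The main local input concerns the de Rham $\varepsilon$-element $\eps_p(V)$ of Kato and Nakamura. It lies in $\Delta_p(T)\otimes\C_p$, where $\Delta_p(T)=\det\RG(\Q_p,T)\otimes\det T$.

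\begin{theorem}\label{local}
Let $T_1,T_2$ be lattices in de Rham representations $V_1,V_2$ of $G_{\Q_p}$, with an isomorphism $T_1/\pi\cong T_2/\pi$. If $\mathbf z_i$ are bases of $\Delta_p(T_i)$ with the same reduction, then
\[
\eps_p(V_1)/\mathbf z_1\in(1+\m)\cdot\eps_p(V_2)/\mathbf z_2 .
\]
\end{theorem}

This congruence is predicted by Kato's local $\varepsilon$-conjecture \cite{FK}. For the trianguline and rank two cases of that conjecture, see \cite{Na1,Na2} and the survey in \cite{IN}.

\subsection{Proof ideas, novelty and difficulty}
A skew-Hermitian representation need not have a lattice with symplectic reduction, so we compare determinants instead of Lagrangian subspaces. We follow the duality formalism of \cite{FP,FK}. The parities appear because $a/a^\iota\equiv(\pi^\iota/\pi)^{v(a)}\pmod\m$ for $a\in E^\times$.

The main difficulty is Theorem \ref{local}. Near the boundary of weight space, the cohomology of a twist of a $(\varphi,\Gamma)$-module is close to a fibre of the module. This idea comes from the description of the kernel of $\psi$ in \cite{Co2,KPX}, which also underlies a conjectural construction in \cite{Na2}. A unit on a disc is constant up to $1+\m$, so we get an approximate basis of $\Delta_p$ that respects congruences. By a theorem of Ishida--Nakamura \cite{IN}, its ratio to $\eps_p$ depends only on the Weil--Deligne representation. Brauer induction reduces us to characters of a $p$-adic field, and we join all of these, up to twist, along one Lubin--Tate disc. Finally, the theorem of Fr\"ohlich--Queyrut \cite{FQ} disposes of the orthogonal residual constituents.

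\subsection{Application to the $p$-parity conjecture}
\begin{maintheorem}\label{A}
Conjecture \ref{conj} holds in each of the following cases.
\begin{enumerate}
\item Every symplectic constituent of $\bar V$ has dimension two or even multiplicity. This includes all $V$ of dimension two.
\item $\iota\ne1$, and the Hermitian pairing $\pi\langle\ ,\ \rangle$ is perfect on a stable lattice.
\item $V=\Ind_F^\Q(V_pB\otimes\tau)$, where $B$ is a non-CM elliptic curve over a totally real field $F$, and $\tau$ is an irreducible Artin representation of a $p$-extension of $F$. Here $E=\Q_p(\mu_{p^m})$ and $\iota$ inverts $\mu_{p^m}$.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{B}
Let $f$ be a newform of weight $2h$ and any nebentypus, with $L(f,h)\neq0$. Let $\mathfrak p\nmid2$ be a prime of its Hecke field $K$ that is ramified over the maximal real subfield. Let $T$ be a lattice in the $\mathfrak p$-adic realization of $\mathcal M=\mathcal M_f(h)$. Let $c^+$ be Deligne's period for $K$-rational bases of $T^+$ and of the tangent space, and call the latter basis $\omega$. Then
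\[
v_{\mathfrak p}\bigl(L(f,h)/c^+\bigr)\equiv b(T,\omega)\pmod2 .
\]
\end{maintheorem}

The Bloch--Kato conjecture predicts equality here. Theorem \ref{B} has no hypothesis on the level or the residual image. We do not prove Conjecture \ref{conj} in general: for symplectic constituents of dimension at least four our result is only relative.

\textbf{Structure of the article:} \S\ref{s2} contains the definitions. Theorem \ref{local} is proved in \S\ref{s3}. In \S\ref{s4} we express $\dd(V)$ through global duality. Theorem \ref{main} is proved in \S\ref{s5}, and the applications in \S\ref{s6}.

\section{Preliminaries}\label{s2}

\subsection{Conventions}
Fix $\bar\Q_p\cong\C$. Superscripts $\pm$ denote the eigenspaces of complex conjugation. The additive characters are $\mathrm e_\ell(\ell^{-m})=e^{2\pi i/\ell^m}$. They give a basis $\zeta$ of $\Z_p(1)$, with period $t$. Uniformizers correspond to geometric Frobenius elements, and the cyclotomic character $\chi_p$ has Hodge--Tate weight $1$.

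Let $\varepsilon_\ell(V)$ be the constant of \cite{De} for the Weil--Deligne representation of $V$ at $\ell$, the character $\mathrm e_\ell$ and the self-dual measure. Put $P_\ell(V)=L_\ell(V,0)^{-1}$, and call a local representation \emph{generic} if $P_\ell(V)P_\ell(V')\ne0$. If the weights $h_i$ are symmetric under $h\mapsto1-h$, put
\[
W_\infty(V)=\prod_{h_i>0}(-1)^{h_i},\qquad W(V)=W_\infty(V)\prod_\ell\varepsilon_\ell(V).
\]
Determinants are graded lines. For non-zero elements of a $\C_p$-line, $a\sim b$ means $a\in(1+\m)b$. We often use that \emph{an analytic function without zeros on a disc is constant up to $\sim$}.

\subsection{The Bloch--Kato exponent and the period}\label{ss:b}
Let $V$ be polarized of dimension $2n$, and let $j:V\to V'$ be the semilinear isomorphism $x\mapsto\langle\ ,x\rangle$. Put $T'=T^*(1)$, $A=V/T$ and $A'=V'/T'$. Write $[H:L]$ for the generalized index, measured by $\OO$-length, with the torsion of $H$ included. For $\omega=(\omega_1,\dots,\omega_n)$ put, as in \cite{FP},
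\begin{align*}
\tam_\ell(T)&=\len H^1(\Q_\ell,T)-v(P_\ell(V))\qquad(\ell\ne p),\\
\tam_p(T)&=\bigl[H^1_f(\Q_p,T):\textstyle\sum\OO\exp\omega_i\bigr]-v(P_p(V)).
\end{align*}
Let $\operatorname{reg}(T)=[H^1_f(\Q,T')/\mathrm{tor}:jH^1_f(\Q,T)/\mathrm{tor}]$, and define
\[
b(T,\omega)=\len\Sha(T)-\operatorname{reg}(T)+\sum_\ell\tam_\ell(T)-\len H^0(\Q,A)-\len H^0(\Q,A').
\]
The subspaces $V^\pm\subset V$ and $\Fil^0\subset D_\dR(V)$ are maximal isotropic. Let $(a_i)$ be a basis of $T^+$. Define $a_i'\in V^-$ and $\omega_i'\in\Fil^0$ by $\langle a'_i,a_l\rangle=\delta_{il}\zeta$ and $\langle\omega'_i,\omega_l\rangle=\delta_{il}t^{-1}\zeta$. The period is defined in $B_\dR\otimes_E\det V$ by
\begin{equation}\label{Omega}
\mathbf v=\bigwedge_i(a_i\wedge a_i'),\qquad\mathbf w=\bigwedge_i(\omega_i\wedge\omega_i'),\qquad t^n\mathbf w=\Omega(T,\omega)\,\mathbf v .
\end{equation}
It is algebraic because $(\det V)(-n)$ has finite order, and up to $\sim$ it does not depend on $(a_i)$. If $\iota=1$, then $\mathbf v$ and $t^n\mathbf w$ are the same symplectic volume form, so $\Omega=1$.

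\subsection{Local $\varepsilon$-elements}
For $\ell\ne p$ put $\Delta_\ell(T)=\det\RG(\Q_\ell,T)$. A generic $V$ is acyclic, so $\Delta_\ell(V)=E$, and we put
\[
\eps_\ell(V)=\varepsilon_\ell(V)P_\ell(V)/P_\ell(V')\in\Delta_\ell(V)\otimes\C_p .
\]

Let $D$ be a $(\varphi,\Gamma)$-module of rank $d$ over the Robba ring $\mathcal R$. Write $\det D=\mathcal R(\delta_D)$, let $\mathcal L(D)\subset\det D$ be the $E$-line on which $(\varphi,\Gamma)$ acts by $\delta_D$, and put $\Delta_p(D)=\det\RG(D)\otimes\mathcal L(D)$. If $D$ comes from a lattice $T$, an unramified period identifies $\mathcal L(D)$ with $\det V$ over $\C_p$, compatibly with integral structures and reduction.

For $D$ de Rham, Nakamura \cite{Na1} defines a basis $\eps_p(D)$ of $\Delta_p(D)$; see \cite[\S3.1]{IN}. Suppose that $D$ is generic, with weights $h_i$ of sum $h$. Then only $H^1(D)$ is non-zero, and $\exp$ and $(\exp^*)^{-1}$ give an isomorphism $\ex:\det D_\dR(D)\to\det H^1(D)$. For any basis $\mathbf w$ of $\det D_\dR(D)$ the definition becomes
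\begin{equation}\label{eps}
\eps_p(D)=\pm\prod_i\Gamma^*(h_i)^{-1}\cdot\varepsilon_p(D)\,\frac{P_p(D)}{P_p(D')}\cdot\ex(\mathbf w)^{-1}\otimes t^h\mathbf w .
\end{equation}
Here $\Gamma^*(a)=(a-1)!$ for $a\geq1$ and $\Gamma^*(a)=(-1)^a/(-a)!$ for $a\le0$. The sign depends only on $d$ and $\dim\Fil^0$. For symmetric weights the product of $\Gamma$-factors is $(-1)^{d/2}W_\infty$.

We use the following results.
\begin{itemize}
\item[(N1)] $\eps_p$ is multiplicative in short exact sequences \cite[\S3]{Na1}.
\item[(N2)] In an analytic family of rank one modules, the elements $\eps_p$ at the de Rham points are interpolated by a basis of $\Delta_p$ \cite[\S4]{Na1}.
\item[(N3)] Let $N\subset D[1/t]$ be Berger's module $\mathbf N_{\rm rig}(D)$, all of whose weights are zero. There is an isomorphism $\operatorname{Exp}:\Delta_p(N(\chi))\to\Delta_p(D(\chi))$, analytic in the character $\chi$ of $\Gamma$, that respects $\eps_p$ at every de Rham $\chi$ \cite[main theorem]{IN}.
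\end{itemize}
Cohomology in families is a perfect complex and commutes with base change \cite{KPX}.

\subsection{Reference bases}
For a finite set of primes $S\ni p$, let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$. Put $\Delta(T)=\det\RG(G_S,T)\otimes\det T^-$.

\begin{lemma}\label{ref}
Let $\Lambda$ be a quotient of $\Z_p[[G_S]]$ that is finite over $\Z_p$. For all representations $T$ over $\OO$, $E$ or $k$ that factor through $\Lambda$, one can choose bases $\mathbf z(T)\in\Delta(T)$ compatible with isomorphisms, short exact sequences and change of coefficients, including $\iota$. The same holds for $G_{\Q_\ell}$, giving bases $\mathbf z_\ell(T)\in\Delta_\ell(T)$.
\end{lemma}
\begin{proof}
By \cite[1.6.5]{FK}, $\RG(G_S,\Lambda)\oplus\Lambda^-$ is represented by a bounded complex $P$ of finitely generated projective right $\Lambda$-modules, and $\Delta(T)=\det(P\otimes_\Lambda T)$. Tate's Euler characteristic formula for the simple $\Lambda$-modules shows that $P^{\rm even}$ and $P^{\rm odd}$ have the same indecomposable summands. Fix an isomorphism between them and take determinants. The local proof is the same.
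\end{proof}
Each argument below involves finitely many representations. We take $S$ and the rings $\Lambda$ large enough for these and their duals.

\section{Comparison of local constants}\label{s3}

\subsection{Comparison at $\ell\ne p$}
\begin{proposition}\label{notp}
The statement of Theorem \ref{local} holds for generic representations of $G_{\Q_\ell}$.
\end{proposition}
\begin{proof}
The complex $\RG(\Q_\ell,T)$ is the fibre of $1-\mathrm{Fr}$ on $\RG(I_\ell,T)$. Hence $\Delta_\ell(T)$ has a tautological basis, compatible with reduction. Since $H^1(I_\ell,V)$ is dual to $V'^{I_\ell}$, this basis is the number
\[
\det(-\mathrm{Fr}\mid V'^{I_\ell})\,P_\ell(V)/P_\ell(V')=\varepsilon_0(V',\mathrm e_\ell^{-1})\,\eps_\ell(V).
\]
We used $\varepsilon(V,\mathrm e_\ell)\varepsilon(V',\mathrm e_\ell^{-1})=1$. Deligne's modified constant $\varepsilon_0$ is a unit whose reduction depends only on $\bar V$ \cite[Th\'eor\`eme 6.5]{De}.
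\end{proof}

\subsection{Approximate bases at $p$}
In the rest of this section we enlarge $E$ freely. Let $Y$ be the variable of $\mathcal R$, so that $t=\log(1+Y)$. Let $\gamma$ generate $\Gamma=\Z_p^\times$, and let $\Gamma_m$ be the subgroup generated by $\gamma_m=1+p^m$. Let $\mathcal W$ be the open disc of characters $\Gamma\to1+\m$.

For each $y\in\bar\Q_p$ with $\rho=|y|<1$ and $t(y)\neq0$, fix $\chi_m\in\mathcal W$ with $\chi_m(\gamma_m)=1+y$. \emph{Eventually} will mean: for $\rho$ close enough to $1$, and $m$ large in terms of $y$. For $\rho$ close to $1$ the $\chi_m$ tend to the boundary of $\mathcal W$, so
\begin{equation}\label{bdry}
|f(\chi_m)|\to1\quad\text{for every $f\in\OO[[\Gamma_1]]$ prime to $\pi$.}
\end{equation}

Write $D^I$ for the sections of $D$ on $|Y|\in I$, and $D_y$ for the fibre at $y$. Fix a basis $e_1,\dots,e_d$ of $D$. On the Banach space $D^{[\rho,\rho]}$, the operator $(1+Y)\gamma_m-(1+y)$ tends in norm to $Y-y$. For large $m$ its image is therefore a complement to $\sum Ee_i=D_y$. The resulting projection $q_m:D^{[\rho,\rho]}\to D_y$ tends in norm to evaluation at $y$. Define
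\begin{equation}\label{lambda}
\lambda_m(x)=\sum_{g\in\Gamma/\Gamma_m}\chi_m(g)^{-1}\,q_m\psi^m\bigl((1+Y)^{-1}gx\bigr).
\end{equation}
The map $x\mapsto\psi^m((1+Y)^{-1}x)$ turns $\gamma_m$ into $(1+Y)\gamma_m$. Thus the sum is well defined and $\lambda_m(gx)=\chi_m(g)\lambda_m(x)$. Also $\lambda_m\circ\varphi=0$.

\begin{lemma}\label{fibre}
Eventually $D(\chi_m^{-1})$ has cohomology only in degree one, and $\lambda_m$ is an isomorphism
\[
H^1(D(\chi_m^{-1}))=D^{\psi=1}/(\gamma-\chi_m(\gamma))\longrightarrow D_y .
\]
The bounds on $\rho$ and $m$ can be taken to be the same for all unramified twists of $D$.
\end{lemma}
\begin{proof}
Fix a radius $\rho_0$ close to $1$, and let $\rho>\rho_0$. Put $X=\gamma-\chi_m(\gamma)$ and $J=[\rho_0^p,\rho_0^{1/p}]$. Since $\psi$ improves convergence, $D^{\psi=1}\subset D^{[\rho_0^p,1)}$. A fixed power of $\gamma$ is close to $1$ on $D^J$, so \eqref{bdry} shows that $X$ is invertible on $D^J$ for large $m$. The same holds on $[\rho_0,\rho_0^{1/p}]$. This gives $H^0=0$, and dually $H^2=0$. The $(\psi,\gamma)$-complex and the finiteness of $D/(\psi-1)$ give the stated description of $H^1$, which has dimension $d$.

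By \cite[Theorem 3.1.1]{KPX}, $Q=(D^{[\rho_0,1)})^{\psi=0}$ is projective of rank $d$ over the functions on a boundary annulus of weight space. So $\dim Q/XQ=d$ for large $m$. The map $\lambda_m:Q/XQ\to D_y$ is onto. Indeed, $Q$ is dense in the kernel of $\psi$ on the circle of radius $\rho^{1/p^m}$, where $\lambda_m$ is continuous and sends $(1+Y)\varphi^m(e_i)$ to $e_i$. Hence this map is bijective.

It remains to show that $1-\varphi:D^{\psi=1}/X\to Q/XQ$ is injective. Suppose that $(1-\varphi)x=Xw$ with $w\in Q$, and put $x_1=X^{-1}x\in D^J$. Then $x_1=w+\varphi x_1$ on $[\rho_0,\rho_0^{1/p}]$, and this equation continues $x_1$ to $[\rho_0^p,1)$. Applying $\psi$ gives $\psi x_1=x_1$, so $x\in XD^{\psi=1}$.

The bounds used depend only on the action of $\Gamma$, which gives the last assertion.
\end{proof}

Let $\mathbf l$ be a basis of $\mathcal L(D)$, and consider
\[
\delta_D(-p^m)\,\bigl((\det\lambda_m)^{-1}\mathbf l(y)\bigr)^{-1}\otimes\mathbf l\ \in\ \Delta_p(D(\chi_m^{-1})).
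\]
Extend this element to a generator of the line bundle $\chi\mapsto\Delta_p(D(\chi))$ on a closed disc in $\mathcal W$ containing $1$ and $\chi_m^{-1}$. Let $\kappa_m(D)\in\Delta_p(D)$ be its value at $1$. Up to $\sim$, this is independent of the extension, and eventually of the basis $(e_i)$. Using adapted bases, one sees that it is eventually multiplicative in short exact sequences.

\begin{lemma}\label{cong}
In the situation of Theorem \ref{local}, let $D_i$ be the module of $V_i$. Eventually $\kappa_m(D_1)/\mathbf z_1\sim\kappa_m(D_2)/\mathbf z_2$.
\end{lemma}
\begin{proof}
Let $\mathbf D_i$ be Fontaine's integral module of $T_i$. Choose overconvergent bases of the $\mathbf D_i$ with the same reduction $(\bar e_l)$ and with exterior product in $\mathcal L(D_i)$. Use them as coordinates, and put
\[
B_a=\Bigl\{\sum c_lY^l:\ v(c_l)\ge\max(0,-l/a)\Bigr\}.
\]
Colmez's module $\mathbf D_i^\sharp$ is a compact $\OO[[Y]]$-module that is stable under $\psi$ and $\Gamma$, contains $\mathbf D_i^{\psi=1}$, and consists of overconvergent elements \cite[II.4, II.7]{Co1}. By Baire's theorem it lies in $Y^{-a}B_a^d$ for some $a$. Enlarge $a$ so that $\varphi^s(Y^a\bar e_l)\to0$ as $s\to\infty$, and take $\rho^{3a+2}>|\pi|$.

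On the circle of radius $\rho$, elements of $Y^{-a}B_a$ have norm at most $\rho^{-a}$, and those divisible by $\pi$ have norm at most $|\pi|\rho^{-2a}$. Since $q_m$ tends to evaluation at $y$, we obtain the following for large $m$ and all $x\in\mathbf D_i^{\psi=1}$.
\begin{itemize}
\item[$(*)$] Up to an error of norm at most $|\pi|\rho^{-2a}$, the sum \eqref{lambda} may be computed by evaluating at $y$ any lifts to $Y^{-a}B_a^d$ of the vectors $\psi^m((1+Y)^{-1}g\bar x)$.
\end{itemize}

Put $\Lambda_1=\OO[[\Gamma_1]]$. The $\mu_{p-1}$-invariants $H_i$ of $\mathbf D_i^{\psi=1}$ form the first Iwasawa cohomology group of $T_i$, and $\lambda_m$ factors through $H_i$. The second Iwasawa cohomology group is finitely generated over $\OO$. Hence $\mathbf D_i^{\psi=1}\to(\mathbf D_i/\pi)^{\psi=1}$ has finite cokernel. Choose $g_0\in\Gamma_1\setminus\{1\}$ acting trivially on both cokernels. Then
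\[
(g_0-1)\sum_{s\ge0}\varphi^s\bigl((1+Y)\varphi^m(Y^a\bar e_l)\bigr)
\]
lifts to $\mathbf D_i^{\psi=1}$. By $(*)$, $\lambda_m$ sends a lift to $(\chi_m(g_0)-1)y^ae_l$, up to an error smaller than $\rho^{a+2}$. By \eqref{bdry}, the $\OO_{\C_p}$-span of $\lambda_m(H_i)$ therefore contains $y^{a+1}\OO_{\C_p}^d$ for large $m$.

Choose $x_{i1},\dots,x_{id}\in H_i$, with the same reductions for $i=1,2$, that form a basis after localization at $(\pi)$. Let $R_i$ be the matrix of their images under $\lambda_m$. The quotient of $H_i$ by their span is killed by an element prime to $\pi$. So $\|R_i^{-1}\|\le\rho^{-a-2}$ for large $m$. By $(*)$,
\[
\|R_1^{-1}R_2-1\|\le|\pi|\rho^{-3a-2}<1,
\]
and $\det R_1\sim\det R_2$.

Finally, choose generators of the inverse determinants of the two Iwasawa complexes with the same reduction. The product $\bigwedge_lx_{il}$ is $f_i$ times the generator, where $f_1,f_2$ are units of $(\Lambda_1)_{(\pi)}$ that agree modulo $\pi$. By \eqref{bdry}, $f_1(\chi_m)\sim f_2(\chi_m)$ for large $m$. The units $\delta_{D_i}(-p^m)$ are also congruent. The lemma follows.
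\end{proof}

For $D$ de Rham, let $\df(D)$ be the function $(y,m)\mapsto\eps_p(D)/\kappa_m(D)\in\C_p^\times/(1+\m)$. We identify two such functions if they eventually agree.

\begin{lemma}\label{mod}
We have $\df(D)=\df(N)$ for $N=\mathbf N_{\rm rig}(D)$.
\end{lemma}
\begin{proof}
For large $a$, the module $t^aN$ is contained in both $N$ and $D$. These inclusions identify the cohomology of $N(\chi)$ and $D(\chi)$, unless the weight $w$ of $\chi$ lies in a finite set of integers. Together with $\mathcal L(D)=t^h\mathcal L(N)$, this gives a meromorphic isomorphism $\operatorname{can}:\Delta_p(N(\chi))\to\Delta_p(D(\chi))$ on $\mathcal W$.

For $\chi=\chi_p^w$ with $w\ll0$, formula \eqref{eps} involves only $\exp^*$, which commutes with the inclusions. By (N3), at these points
\[
\operatorname{Exp}=G(w)^{-1}\operatorname{can},\qquad G(w)=\prod_i\Gamma^*(h_i+w)/\Gamma^*(w).
\]
Here $G$ is a quotient of monic polynomials and has degree $h$. These points accumulate in $\mathcal W$, so the identity holds on all of $\mathcal W$.

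At $\chi_m^{-1}$ we have $w=-t(y)/\log(1+p^m)\to\infty$. Hence eventually $G(w)^{-1}\sim(-p^m)^ht(y)^{-h}$. Under $\lambda_m$, the inclusions induce maps of fibres that tend to their values at $y$. Since $\mathbf l_D(y)=t(y)^h\mathbf l_N(y)$ and $\delta_D(x)=x^h\delta_N(x)$, the map $\operatorname{Exp}$ matches, up to $\sim$, the elements used to define $\kappa_m(N)$ and $\kappa_m(D)$. It is an isomorphism on $\mathcal W$, so $\operatorname{Exp}\kappa_m(N)\sim\kappa_m(D)$. It also matches the $\varepsilon$-elements.
\end{proof}

\subsection{A Lubin--Tate disc}
Let $K/\Q_p$ be finite, with residue field of order $q$ and group of roots of unity $\mu_K$. Given a uniformizer $\varpi$, view characters of $\OO_K^\times$ as characters of $G_K$ trivial on $\varpi$. Choose $\varpi$ with $q\notin\varpi^\Z$, and a character $\delta_0$ of $\mu_K$ whose reduction, so viewed, is neither $1$ nor $\bar\chi_p$. (If $q=3$, this may require changing the sign of $\varpi$.)

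Let $\mathfrak X$ be the variety of locally $K$-analytic characters of $\OO_K^\times$ that extend $\delta_0$. Call $\delta\in\mathfrak X$ \emph{special} if $\delta(x)=\eta(x)x^h$ with $\eta$ of finite order and $h\ge1$.

\begin{proposition}\label{LT}
The function $\df(\Ind_K^{\Q_p}\delta)$ is the same for all special $\delta$.
\end{proposition}
\begin{proof}
Take the Lubin--Tate group with $[\varpi](Z)=\varpi Z+Z^q$. Let $\log_K$ be its logarithm, $\partial=d/d\log_K$, and $\xi=(\xi_m)$ a basis of its Tate module, with period $t_K$. Let $\exp(\Omega_K\log_KZ)$ generate its homomorphisms to $\hat{\mathbb G}_m$ over $\OO_{\C_p}$. By \cite{ST}, the formula
\[
f(Z)=\int\exp(x\Omega_K\log_KZ)\,d\mu_f(x)
\]
identifies the ring $\mathcal H$ of functions on the open disc over $\C_p$ with the locally $K$-analytic distributions on $\OO_K$, and identifies the disc with the character variety of $\OO_K$. Composition with a multiple of $\log:\OO_K^\times\to K$, followed by a translation, maps this disc onto $\mathfrak X_{\C_p}$.

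By the choice of $\delta_0$, the universal deformation of the common reduction of the $\delta\in\mathfrak X$ has cohomology only in degree one, free of rank $[K:\Q_p]$. The same holds for its dual. We will show that the elements $\eps_p(\Ind\delta)$ are the values of a nowhere vanishing analytic section of $\Delta_p$ over $\mathfrak X_{\C_p}$. The ratio of this section to a basis over the deformation ring is then constant up to $\sim$, and Lemma \ref{cong} finishes the proof.

\emph{Step 1: the Coleman class.} For a norm compatible system of units $u$ in the Lubin--Tate tower, with Coleman series $g_u$, put $f_u=\partial\log g_u$ and
\[
\Col_\delta(u)=\int_{\OO_K^\times}\delta(x)x^{-1}\,d\mu_{f_u}(x).
\]
This functional is $\delta$-equivariant, so it factors through the class $u_\delta\in H^1(K,\delta^{-1}\chi_p)$ of $u$. By Tate duality it defines $\Col_\delta\in H^1(K,\delta)\otimes\C_p$, analytic in $\delta$. We claim that it never vanishes.

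Let $\varphi f=f\circ[\varpi]$, and let $\Psi$ be Coleman's trace divided by $\varpi$, so that $\Psi\varphi=q/\varpi$. The $f_u$ span $\OO_K[[Z]]^{\Psi=1}$ over $\OO_K$ \cite[Theorems 5.13 and 6.2]{SV}. The operator $\Theta f=(1-q)^{-1}Z^{q-1}\varphi f$ is a right inverse of $\Psi$, and it is a contraction on every closed disc. Hence
\[
1-\Theta(1-\Theta)^{-1}(\Psi-1)
\]
is a continuous projector onto $\mathcal H^{\Psi=1}$ that preserves $\OO_K[[Z]]$. So the $f_u$ span a dense subspace of $\mathcal H^{\Psi=1}$.

On this space, restriction of distributions to $\OO_K^\times$ is the operator $1-\frac\varpi q\varphi$. It is bijective on $Z^a\mathcal H$ for large $a$, by the geometric series, and on $\mathcal H/Z^a$ because $q\notin\varpi^\Z$. It therefore maps $\mathcal H^{\Psi=1}$ onto $\mathcal H^{\Psi=0}$, the space of all distributions on $\OO_K^\times$. This proves the claim.

\emph{Step 2: its special values.} Let $\delta=\eta x^h$. Its Weil character is $w(x)=\delta(x)x^{-h}$, and $\mathbf d=t_K^{-h}\xi^h$ spans its tangent space. Kato's reciprocity law \cite[II, Theorem 2.1.7]{Ka1} (see also \cite{SaV}) says that, at level $m\ge1$,
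\[
\exp^*(u\otimes\xi^{-h})=\pm\frac{\varpi^{-mh}}{(h-1)!}\,(\partial^{h-1}f_u)(\xi_m)\,\mathbf d^*,
\]
with a fixed sign. Let $\mathrm e_K(x/\varpi^m)$ be the value at $\xi_m$ of the series $\exp(x\Omega_K\log_KZ)$. This is an additive character of $K$ of conductor $\OO_K$, and
\[
(\partial^{h-1}f_u)([a]\xi_m)=\Omega_K^{h-1}\int x^{h-1}\mathrm e_K(ax/\varpi^m)\,d\mu_{f_u}.
\]
If $\eta$ has conductor $m\ge1$, sum against $\eta^{-1}(a)$ and use $\varepsilon(w,\mathrm e_K)=\varpi^{-mh}\sum_a\eta^{-1}(a)\mathrm e_K(a/\varpi^m)$. Dualizing gives
\begin{equation}\label{rec}
\exp(\mathbf d)=\pm\frac{\Omega_K^{h-1}\,\varepsilon(w,\mathrm e_K)}{(h-1)!}\,\frac{P_p(\Ind\delta)}{P_p((\Ind\delta)')}\,\Col_\delta .
\end{equation}
This also holds for $\eta=1$. In that case the trace from level one produces $(1-\varpi^{-h})(\partial^{h-1}f_u)(0)$, while $\Omega_K^{h-1}\Col_\delta(u)=(1-\varpi^h/q)(\partial^{h-1}f_u)(0)$.

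\emph{Step 3: the other embeddings.} Let $\sigma:K\to E$ be different from the inclusion. By Tate's theorem, the logarithm of the Lubin--Tate character is a coboundary in $\C_p\otimes_{K,\sigma}E$. On an affinoid of $\mathfrak X$, the universal character is, on an open subgroup of $G_K$, the exponential of a multiple of this logarithm. Exponentiation and finite Galois descent show that $\C_p\hat\otimes_{K,\sigma}\delta$ is generated by its invariants $D_\sigma$, which form a line bundle. Its first cohomology is then $D_\sigma\log\chi_p$. An extension of $\sigma$ to an element of $G_{\Q_p}$ trivializes $D_\sigma$ over $\C_p$. We obtain an analytic map
\[
\operatorname{Sen}_\delta:H^1(K,\delta)\otimes\C_p\longrightarrow\C_p^{[K:\Q_p]-1}.
\]
Its cokernel embeds in the $H^2$ of the rank one module with character $\delta\prod_{\sigma\ne\rm id}\sigma$. By \cite[Proposition 6.2.8]{KPX}, this group vanishes unless $\delta(x)=|x|_Kx^a$ for an integer $a$. That is excluded by $\delta(\varpi)=1$ and $q\notin\varpi^\Z$. So $\operatorname{Sen}_\delta$ is always onto.

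At special points, $\operatorname{Sen}_\delta$ is $\exp^*$ followed by the periods, so it kills $\Col_\delta$ by \eqref{rec}. Special points accumulate, so it kills $\Col_\delta$ everywhere. By Step 1, the exterior product $\mathbf h(\delta)$ of $\Col_\delta$ with lifts of the standard basis is a nowhere vanishing section of $\det H^1$.

\emph{Step 4: conclusion.} Write $\mathrm e_K(x)=\mathrm e_p(\Tr(\beta x))$ with $\beta\in K^\times$. Our homomorphism to $\hat{\mathbb G}_m$ is then $x\xi\mapsto\Tr(\beta x)\zeta$ on Tate modules, and multiplication by $\Omega_K$ on Lie algebras. Functoriality of the Hodge--Tate sequence gives $\Omega_K=\beta\,\theta(t/t_K)$, where $\theta:B_\dR^+\to\C_p$. Up to factors independent of $\delta$, we also have
\[
\varepsilon(w,\mathrm e_K)=\delta(\beta)\beta^{-h}\,\varepsilon_p(\Ind\delta).
\]
The period matrix of $\Ind\delta$ is diagonal in the basis of cosets. Its entries are $t_K^{-h}$ and the periods of Step 3. Substitute these facts and \eqref{rec} into \eqref{eps}. The factorials, the Euler factors, the $\varepsilon$-constants and the $h$-th powers cancel. What remains is a constant multiple of $\delta(\beta)^{-1}\mathbf h(\delta)^{-1}$, tensored with the basis of $\det\Ind\delta$ given by the cosets. This is the required section.
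\end{proof}

\subsection{Comparison at $p$}
\begin{proof}[Proof of Theorem \ref{local}]
By \cite{Be}, de Rham modules with all weights zero are equivalent, by an exact functor, to Weil--Deligne representations. So by (N1) and Lemma \ref{mod}, $\df$ factors through a homomorphism on the Grothendieck group of representations of the Weil group of $\Q_p$.

Let $N$ have weights zero, and let $N_\alpha$ be its unramified twist by $\alpha$, with $\alpha$ in a closed annulus. The elements $\eps_p(N_\alpha)$ form an analytic generator of $\Delta_p$. To see this, we may assume that $N$ is irreducible. If it has rank one, use (N2). Otherwise it has no inertia invariants, and \eqref{eps} involves only powers of $\alpha$ and the isomorphism $\exp^*$. The latter is the natural map to the $\Gamma$-cohomology of $N/t$, so it is analytic in $\alpha$.

The elements $\kappa_m(N_\alpha)$ are also eventually represented by an analytic generator. Indeed, \eqref{lambda} makes sense in the family, Lemma \ref{fibre} is uniform in $\alpha$, and line bundles on the product of a closed annulus and a closed disc are trivial \cite[Theorem 3.25]{vdP}. A unit on a closed annulus is a monomial up to $\sim$. Thus eventually $\df(N_\alpha)=C\alpha^a$ on the annulus, where $C$ and $a\in\Z$ may depend on $y$ and $m$.

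Apply this to $\Ind_K^{\Q_p}w$, where $w$ is a smooth character of $K^\times$, with restriction $\eta$ to $\OO_K^\times$. The inclusion $\mu_K\subset E^\times$ generates the characters of $\mu_K$. So $\eta x^h$ is special for infinitely many $h$. The corresponding Weil characters are unramified twists of $w$, and their values $\varpi^{-h}$ at $\varpi$ have distinct absolute values. Take the annulus large enough to contain $1$ and two of these twists. Proposition \ref{LT} then forces $a=0$, and shows that $\df(\Ind_K^{\Q_p}w)$ depends only on $K$.

By Brauer induction, the virtual representations of dimension zero are generated by the differences $\Ind_K^{\Q_p}w-\Ind_K^{\Q_p}w'$ \cite[(2.3.1)]{Ta}. Hence $\df(D)$ depends only on the rank of $D$. Now apply Lemma \ref{cong}.
\end{proof}

\begin{corollary}\label{ss}
Let $V$ be a generic representation of $G_{\Q_\ell}$, de Rham if $\ell=p$. Up to $\sim$, the number $e_\ell(V)=\eps_\ell(V)/\mathbf z_\ell(V)$ depends only on $\bar V$.
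\end{corollary}
\begin{proof}
After a ramified extension of $E$, there is a lattice with semisimple reduction. Apply Proposition \ref{notp} or Theorem \ref{local}.
\end{proof}

\section{Selmer groups}\label{s4}

\subsection{A residual invariant}
Put $\RG_c(T)=\RG(G_S,T')^*[-3]$. Poitou--Tate duality gives a triangle $\RG_c(T)\to\RG(G_S,T)\to\bigoplus_{\ell\in S}\RG(\Q_\ell,T)$, and $\zeta$ identifies $T'^-$ with the dual of $T^+$. Taking determinants gives
\[
\Phi:\Delta(T)\xrightarrow{\ \sim\ }\Delta(T')\otimes\bigotimes_{\ell\in S}\Delta_\ell(T),
\]
compatibly with change of coefficients. Define a unit $u(T)$ by $u(T)\Phi(\mathbf z(T))=\mathbf z(T')\otimes\bigotimes\mathbf z_\ell(T)$. It is multiplicative in short exact sequences, up to a sign that depends only on the ranks of the $\pm$-eigenspaces. In particular it takes the same value on an extension and on the split extension.

Call a $k$-representation $M$ of $G_S$ \emph{admissible} if its semisimplification is self-dual and, for each $\ell\in S$, its restriction to $G_{\Q_\ell}$ lifts to a lattice $T_\ell$ in a generic representation $V_\ell$, de Rham if $\ell=p$. Put
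\[
\phi(M)=u(M)\prod_{\ell\in S}e_\ell(V_\ell)\in\C_p^\times/(1+\m).
\]
By Corollary \ref{ss}, $\phi(M)$ \emph{depends only on the semisimplification of $M$}. It is multiplicative in direct sums, up to a sign that depends only on the dimensions.

\subsection{Comparison with Selmer groups}
The sign $(-1)^{r(V)}$ comes from the following lemma.

\begin{lemma}\label{sign}
Let $C,C'$ be perfect complexes over a field with involution $\iota$, with cohomology in degrees $0$ to $3$ and a perfect pairing of degree $3$. Let $j:C\to C'$ be a semilinear isomorphism. Suppose that $\langle x,jx_1\rangle=\nu\langle x_1,jx\rangle^\iota$ on cohomology, where $\nu=\pm1$. Let $\mathbf c\in\det C$ be formed from bases of $H^0,H^1$ and the dual bases of $H^3,H^2$. Then the duality isomorphism $\det C\to\det C'$ sends $\mathbf c$ to $\nu^{\dim H^0+\dim H^1}j\mathbf c$.
\end{lemma}
\begin{proof}
Replace $C$ by its cohomology. This is an orthogonal sum of planes with bases $(x_0,x_3)$ and $(x_1,x_2)$, where the index is the degree and $\langle x_3,jx_0\rangle=\langle x_2,jx_1\rangle=1$. Each plane has Euler characteristic zero. So the factor is $s_0^{\dim H^0}s_1^{\dim H^1}$, where $s_0,s_1$ are the factors for the two kinds of plane.

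We compute these by introducing differentials that depend on a variable $X$. Once $X$ is inverted the complexes are acyclic, and duality respects their canonical bases. The differentials $x_1\mapsto Xx_2$ and $jx_1\mapsto\nu Xjx_2$ satisfy the Leibniz rule for the pairing. The canonical bases are $X\mathbf c$ and $\nu Xj\mathbf c$, so $s_1=\nu$. On the sum of the two planes, the Leibniz rule holds for $x_0\mapsto Xx_1$, $x_2\mapsto-Xx_3$, with the same formulas on $C'$. So $s_0s_1=1$.
\end{proof}

From now on, $\pm$ denotes a sign that depends only on $n$. The graded lines below have degrees that depend only on $n$. Reordering them, or changing the sign of a map of complexes, therefore produces only such signs.

\begin{proposition}\label{global}
There are signs $s(n)$ such that $\dd(V)\sim s(n)\,\phi(T/\pi)$ for every polarized $V$ of dimension $2n$ and all $T$ and $\omega$.
\end{proposition}
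\begin{proof}
The local cohomology of $V$ vanishes, except for $H^1(\Q_p,V)$. Let $C$ be the fibre of
\[
\RG(G_S,V)\to\bigl(H^1(\Q_p,V)/H^1_f\bigr)[-1],
\]
and define $C'$ in the same way for $V'$. There is also a triangle $\RG_c(V)\to C\to H^1_f(\Q_p,V)[-1]$. It is dual to the defining triangle of $C'$, under a perfect pairing of degree $3$ between $C$ and $C'$ \cite[\S6.3]{Ne1}. The cup product is graded commutative \cite[\S6.5]{Ne1}, so Lemma \ref{sign} applies with $\nu=-1$. Here $H^0(C)=0$ and $\dim H^1(C)=r(V)$.

Let $\mathbf c$ be as in that lemma. In the notation of \eqref{Omega}, put
\[
\mathbf f=\bigwedge\exp\omega_i,\qquad\mathbf f'=\bigwedge(\exp^*)^{-1}\omega_i',\qquad\mathbf a=\bigwedge a_i,\qquad\mathbf a'=\bigwedge a'_i .
\]
Then $\mathbf s=\mathbf c\otimes\mathbf f'^{-1}\otimes\mathbf a'$ is a basis of $\Delta(V)$, and
\[
\mathbf s=\pm(\mathbf c\otimes\mathbf f\otimes\mathbf a^{-1})\otimes\ex(\mathbf w)^{-1}\otimes\mathbf v .
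\]
Duality sends $\mathbf c$, $\mathbf f$ and $\mathbf a^{-1}$ to $(-1)^{r(V)}j\mathbf c$, $\pm j\mathbf f'^{-1}$ and $\pm j\mathbf a'$. Therefore
\begin{equation}\label{Phi}
\Phi(\mathbf s)=\pm(-1)^{r(V)}\,j\mathbf s\otimes\ex(\mathbf w)^{-1}\otimes\mathbf v .
\end{equation}
Write $\mathbf z(V)=\alpha\mathbf s$. By Lemma \ref{ref}, $\mathbf z(V')=\alpha^\iota j\mathbf s$. Also $P_\ell(V')=P_\ell(V)^\iota$. Combining \eqref{Omega}, \eqref{eps} and \eqref{Phi}, we get
\[
u(T)\prod_{\ell\in S}e_\ell(V)=\pm(-1)^{r(V)}\,W(V)\,\Omega(T,\omega)\,\frac{\alpha^\iota}{\alpha}\prod_{\ell\in S}\frac{P_\ell(V)}{P_\ell(V)^\iota}.
\]
Since $a/a^\iota\sim(\pi^\iota/\pi)^{v(a)}$, it remains to prove that
\begin{equation}\label{val}
v(\alpha)+\sum_{\ell\in S}v(P_\ell(V))\equiv b(T,\omega)\pmod2 .
\end{equation}

The element $\mathbf z(V')$ generates $\Delta(T')$, and $\mathbf a$ generates $\det T^+$. So $\alpha^\iota\,\mathbf c\otimes\mathbf f$ generates $\det\RG_c(T)$. The integral Selmer complex $C(T)$ lies in a triangle
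\[
\RG_c(T)\to C(T)\to\bigoplus_{\ell\in S}H^1_f(\Q_\ell,T)[-1].
\]
Its cohomology is as follows. The group $H^1$ is $H^1_f(\Q,T)$, with torsion $H^0(\Q,A)$. The group $H^2$ is dual to the Selmer group of $A'$; its torsion is dual to $\Sha(T')$, and its free quotient is $\operatorname{Hom}(H^1_f(\Q,T'),\OO)$. The group $H^3$ is dual to $H^0(\Q,A')$.

Now take indices with respect to $\mathbf c$ and $\mathbf f$. Modulo $2$, the two free parts contribute $\operatorname{reg}(T)$, and the local term at $\ell$ contributes $\tam_\ell(T)+v(P_\ell(V))$. Moreover $\len\Sha(T')=\len\Sha(T)$ by \cite{Fl}, and $\tam_\ell=0$ outside $S$. This gives \eqref{val}.
\end{proof}

\section{Relative $p$-parity conjecture}\label{s5}

For $M$ admissible of dimension $2n$, put $\dd(M)=s(n)\phi(M)$. Proposition \ref{global} already gives $\dd(V_1)\sim\dd(V_2)$ when $\bar V_1\cong\bar V_2$. We now show that three kinds of constituent contribute nothing.

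\subsection{Hyperbolic constituents}
For an Artin representation $\rho$, put $U=\rho(p-1)$ and $H(\rho)=U\oplus U'$. This is polarized with $\iota=1$, and its reduction is $\bar\rho\oplus\bar\rho'$.

\begin{lemma}\label{hyp}
We have $\dd(H(\rho))=1$. On admissible representations, $\dd$ is multiplicative in direct sums.
\end{lemma}
\begin{proof}
Global duality gives $r(U)-r(U')=\dim t_U-\dim U^+=\dim\rho^-$. We have $W_\infty=1$ and $\varepsilon_\ell(U)\varepsilon_\ell(U')=(\det\rho)_\ell(-1)$. By reciprocity the product of these over all $\ell$ is $(-1)^{\dim\rho^-}$. This proves the first claim. The failure of multiplicativity is a sign that depends only on the dimensions. The representations $H(\rho)$ show that this sign is trivial.
\end{proof}

\subsection{Orthogonal constituents}
Let $F$ be a number field, and let $N$ be a two-dimensional $\bar\F_p$-representation of $G_F$ with a perfect symmetric pairing to $\bar\F_p(1)$. We call $\Ind_F^\Q N$ \emph{dihedral orthogonal}.

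\begin{lemma}\label{ind}
In the Grothendieck group of $\bar\F_p$-representations of $G_\Q$, modulo the classes $x+x'$, every orthogonal representation $M$ is a sum of dihedral orthogonal ones.
\end{lemma}
\begin{proof}
The spaces $M^+$ and $M^-$ are dual, so $\dim M$ is even. Let $G$ be a finite quotient of $G_\Q$ through which $M$ and $\bar\chi_p$ factor. By Solomon's induction theorem, an odd multiple of the trivial character is an integral combination of the characters $\Ind_H^G1$, where $H$ is an extension of a $2$-group by a cyclic group of odd order. Since $2[M]=[M]+[M]'$, it suffices to treat the semisimplifications of the restrictions $M|_H$.

Each of these is again orthogonal, and factors through a supersolvable group of order prime to $p$. Lift it, with its pairing, to $\C$. A supersolvable subgroup of a compact Lie group normalizes a maximal torus \cite{BS}. Applied to a compact group of orthogonal similitudes, this shows that $H$ permutes the planes of an orthogonal decomposition. So the representation is a sum of representations induced from orthogonal planes. Now reduce modulo $\m$.
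\end{proof}

\begin{proposition}\label{orth}
A dihedral orthogonal representation $M$ is admissible, and $\dd(M)=1$.
\end{proposition}
\begin{proof}
Let $n=[F:\Q]$, and let $(r_1,r_2)$ be the signature of $F$. The two isotropic lines of $N$ define a quadratic \'etale algebra $L=F(\beta)$, with involution $\vartheta\beta=-\beta$. Then $M=\Ind_L^\Q\bar\chi$, where $\bar\chi$ is an id\`ele class character of $L$ that restricts to $\bar\chi_p$ on the id\`eles of $F$. In particular the real places of $F$ split in $L$.

The space $M$ is a sum of lines $M_\tau$ indexed by the maps $\tau:L\to\C$, and $M_\tau$ is dual to $M_{\tau\vartheta}$. We choose a set $\Sigma$ containing one element of each pair $\{\tau,\tau\vartheta\}$. Above a real place of $F$, take the $\tau$ with $M_\tau\subset M^+$. Above a complex place, take a pair $\{\tau,\bar\tau\vartheta\}$. The intersection of the maximal isotropic subspaces $M^+$ and $\bigoplus_\Sigma M_\tau$ has even codimension $2r_2$ in each. So the two subspaces define the same volume form $\mathbf v$ by the recipe in \eqref{Omega}.

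\emph{Local lifts.} At a finite place $\mathfrak l$ of $F$, multiply the Teichm\"uller lift of $\bar\chi_{\mathfrak l}$ by the square root of the pro-$p$ part of the cyclotomic character of $L_{\mathfrak l}$. Above $p$, multiply also by a character $L_{\mathfrak l}^\times/F_{\mathfrak l}^\times\to1+\m$ that equals $\prod_{\tau\in\Sigma,\,\tau|\mathfrak l}\tau(x/\vartheta x)^{1/2}$ near $1$. Such a character exists because $1+\m$ is divisible. We can choose it so that the resulting Weil character is ramified at each place of $L$ above $\mathfrak l$.

We obtain lifts $\chi_{\mathfrak l}$ that restrict to $\chi_p$ on $F_{\mathfrak l}^\times$. Those above $p$ have weight $1$ on $\Sigma$ and weight $0$ elsewhere. Induction gives lattices $T_\ell$ with perfect symmetric pairings, in generic representations $V_\ell$, that lift $M$. So $M$ is admissible. The choice of $\Sigma$ gives $t^n\mathbf w=\mathbf v$ for $V_p$, where $\mathbf v$ now also denotes the lifted volume form.

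\emph{Duality.} By local duality, $\RG(\Q_\ell,T_\ell)$ is an extension of the dual of $H^1_f(\Q_\ell,T_\ell)[-1]$, shifted by $-2$, by this same complex. A basis of the determinant of one, together with the dual basis for the other, gives a canonical basis $\mathbf o_\ell$ of $\det\RG(\Q_\ell,T_\ell)$. Over $E$ it equals $1$ for $\ell\ne p$, and $\pm\ex(\mathbf w)^{-1}$ for $\ell=p$.

Reduce these local conditions modulo $\pi$ in the derived sense, and form the Selmer complex of $M$. It is self-dual, and Lemma \ref{sign} applies with $\iota=1$ and $\nu=1$. The derivation of \eqref{Phi} now gives
\[
\Phi(\mathbf s)=\pm j\mathbf s\otimes\bigotimes_\ell\mathbf o_\ell\otimes\mathbf v .
\]
Here $j$ is linear, so this also holds with $\mathbf z(M)$ in place of $\mathbf s$. Since $P_\ell(V_\ell)=P_\ell(V'_\ell)$, we conclude that
\begin{equation}\label{orthsign}
\dd(M)\sim\pm\prod_\ell\varepsilon_\ell(V_\ell).
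\end{equation}

\emph{Reciprocity.} Let $w_{\mathfrak l}$ be the Weil character of $\chi_{\mathfrak l}$. Then $w_{\mathfrak l}|\cdot|_L^{-1/2}$ is trivial on $F_{\mathfrak l}^\times$. The root number of such a character is its value at $\beta$; this is \cite[Theorem 3]{FQ}, and it is elementary at split places. By global inductivity, the product of the Langlands constants of $L/\Q$ at the finite places is the inverse of their product at the infinite places, namely $(-1)^{r_2}$. Using the product formula and the reciprocity law for $\bar\chi$, we get
\[
\prod_\ell\varepsilon_\ell(V_\ell)=(-1)^{r_2}\prod_{\mathfrak l\nmid\infty}\chi_{\mathfrak l}(\beta)\prod_{\tau\in\Sigma}\frac{|\tau\beta|}{\tau\beta}\sim(-1)^{r_2}\,\bar\chi_\infty(\beta)\prod_{\tau\in\Sigma}\frac{|\tau\beta|}{\tau\beta}.
\]
A real place contributes $\operatorname{sgn}(-\tau\beta)\operatorname{sgn}(\tau\beta)=-1$. A complex place contributes $|\tau\beta|^2/(-|\tau\beta|^2)=-1$. The total is $(-1)^{r_1}=(-1)^n$.

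By \eqref{orthsign}, $\dd(M)$ therefore depends only on $n$. For $L=F\times F$ the representation $M$ has the same semisimplification as the reduction of some $H(\rho)$. So $\dd(M)=1$ by Lemma \ref{hyp}.
\end{proof}

\subsection{Symplectic constituents of dimension two}
\begin{lemma}\label{two}
An irreducible symplectic $M$ of dimension two is the reduction of a polarized $V$ with $\dd(V)=1$.
\end{lemma}
\begin{proof}
We have $\det M=\bar\chi_p$. By Serre's conjecture \cite{KW}, $M$ comes from an eigenform of level prime to $p$ and weight $\equiv2\pmod{p-1}$. After multiplying by the Hasse invariant if necessary, and lifting by the Deligne--Serre lemma, we may assume that the weight is $\equiv2\pmod{2(p-1)}$. The nebentypus has $p$-power order, so a twist by a character of $p$-power order makes it trivial.

The self-dual twist $V$ of the Galois representation of this form is pure and has reduction $M$. Nekov\'a\v r \cite[Theorem B]{Ne3} proved the $p$-parity conjecture, for odd $p$, for newforms of trivial nebentypus with irreducible residual representation. So $\dd(V)=1$.
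\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The class $[\bar V_1]+[\bar V_2]$ is self-dual. By the hypothesis and Lemma \ref{ind},
\[
[\bar V_1]+[\bar V_2]=\sum_i[M_i]+x+x',
\]
where $x$ is a virtual representation and each $M_i$ is dihedral orthogonal or as in Lemma \ref{two}. By Brauer lifting, $x=[\bar\rho_1]-[\bar\rho_2]$ for Artin representations $\rho_1,\rho_2$. Enlarge $S$ and the rings $\Lambda$ to include all these representations.

The reduction of $V_1\oplus V_2\oplus H(\rho_2)$ has the same semisimplification as the sum of the $M_i$ and the reduction of $H(\rho_1)$. Propositions \ref{global} and \ref{orth} and Lemmas \ref{hyp} and \ref{two} now give $\dd(V_1)\dd(V_2)\sim1$.

Taking $V_1=V_2$ with the same auxiliary choices shows that $\dd(V)\sim\pm1$. Taking different choices shows that the sign does not depend on them. The general case then gives $\dd(V_1)\sim\dd(V_2)$.
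\end{proof}

\section{New cases of the $p$-parity conjecture}\label{s6}

\begin{proof}[Proof of Theorem \ref{A}]
For (1), take $V_2=0$ in Theorem \ref{main}. In case (2), the reduction of the lattice has a perfect symmetric pairing. Then so does its semisimplification, and symplectic constituents have even multiplicity.

In case (3), $\bar\tau$ is trivial and of odd dimension. So $\dd(V)\equiv\dd(\Ind_F^\Q V_pB)$ by Theorem \ref{main}. The right side is $1$ by Nekov\'a\v r's $p$-parity theorem for non-CM elliptic curves over totally real fields \cite{Ne3,Ne5}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Poincar\'e duality gives a skew-Hermitian pairing on the realizations of $\mathcal M$. The $\mathfrak p$-adic realization $V$ is pure, so it is polarized, with $\iota\neq1$ induced by complex conjugation. By \cite[Theorem 14.2]{Ka2}, $r(V)=0$.

Form $\mathbf v$ and $\mathbf w$ from the $K$-rational bases. Under the complex comparison isomorphism,
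\[
\bigwedge_i(a_i\wedge\omega_i')=c^+\,\mathbf w=(2\pi i)^{-n}\,\overline{c^+}\,\mathbf v .
\]
The first equality is the definition of $c^+$. The second follows by pairing the $\omega'_i$ with the $a_l$. The motive $(\det\mathcal M)(-n)$ is that of a Dirichlet character, so its complex and $p$-adic periods are the same algebraic number. Hence $\Omega(T,\omega)=\overline{c^+}/c^+$.

By Shimura's theorem, $\mathcal L=L(f,h)/c^+$ lies in $K^\times$. The functional equation and local--global compatibility give $L(f,h)=W(V)\overline{L(f,h)}$. Therefore
\[
W(V)\,\Omega(T,\omega)=\mathcal L/\bar{\mathcal L}\equiv(-1)^{v_{\mathfrak p}(\mathcal L)}\pmod{\mathfrak p}.
\]
Theorem \ref{A}(1) completes the proof.
\end{proof}

\begin{example}
Let $B/\Q$ be a principally polarized abelian variety of dimension $n$ with good reduction at $p$, of any Newton polygon. Put $T=T_pB$ and $V=V_pB$. Let $\chi\ne1$ be a character of $p$-power order and conductor $p^m$, with values in $E=\Q_p(\chi)$. Put $g=\sum_a\mathrm e_p(a/p^m)\otimes\chi(a)$, and let $\omega$ be $g$ times a basis of the Lie algebra of $B$.

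Then $\Omega=(g^2/p^m)^n$ and $\varepsilon_p(V\otimes\chi)=(p^m/g)^{2n}p^{-mn}$, so their product is $1=\varepsilon_p(V)$. For $\ell\neq p$ we have $\varepsilon_\ell(V\otimes\chi)\sim\varepsilon_\ell(V)$. Theorem \ref{main} gives
\[
r(V)\equiv r(V\otimes\chi)+\len\Sha(T\otimes\chi)+\sum_\ell\tam_\ell(T\otimes\chi)\pmod2 .
\]
This holds at every layer of the cyclotomic tower. It plays the role of the congruence between $r(V)$ and the Iwasawa $\lambda$-invariant that is used in \cite{GJS} in the Panchishkin case.
\end{example}

\end{document}
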